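\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage{amsfonts,amsthm,hyperref}

\title{Polynomial Lyapunov gaps\\ for large matrices with diagonal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\maketitle

\begin{abstract}
Each member of a sequence of invertible $d\times d$ matrices is multiplied by an independent random diagonal matrix, with noise of strength $\lambda$. Under an irreducibility condition of strength $\delta$, all gaps of the Lyapunov spectrum are shown to be at least of the order $\lambda^2/(d^{5}\log(d/\lambda\delta))$. This is a version of the Goldsheid-Margulis theorem which is polynomial in the dimension, although each factor contains only $d$ random entries and $\lambda$ need not decrease with $d$. It follows that the dynamics on every Grassmannian reaches its Furstenberg measure in polynomial time, and that the localization length of the random hopping model at the band center is polynomially bounded on strips of even width. The proof rests on the positivity of the Coulomb energy in two dimensions.
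\end{abstract}

\vspace{.5cm}

\section{Model, main results and comments}

This paper is about products $\Phi_n=\Tt_n\cdots\Tt_1$ of random matrices of size $d\geq 2$ of the form
\begin{equation}
\label{eq-Model}
\Tt_n\;=\;e^{\lambda V_n}\,\Rr_n\;,
\qquad
V_n\;=\;\textnormal{diag}(v_{n,1},\dots,v_{n,d})\;.
\end{equation}
The \textit{unperturbed} matrices $\Rr_n\in\textnormal{GL}(d,\CM)$ are deterministic. They may be real or complex and may depend on $n$. The coupling constant $\lambda$ lies in $(0,1]$. There are two hypotheses, with parameters $K\geq 1$, $\delta\in(0,1]$ and $m\in\mathbb{N}$.

\begin{itemize}
\item[(H1)] The $v_{n,i}$ are independent and real. Each has a density supported by an interval in $[-1,1]$. On this interval, the density is bounded by $K$ and its logarithm is $K$-Lipschitz.

\item[(H2)] One has $\|\Rr_n\|\leq 1$ and $\|\Rr_n^{-1}\|\leq\delta^{-1}$. Moreover, let $n\geq 0$ and let $S_0,\dots,S_m$ be non-empty proper subsets of $\{1,\dots,d\}$ of equal cardinality. Then there are $t\in\{1,\dots,m\}$, $j\in S_{t-1}$ and $i\notin S_t$ with $|(\Rr_{n+t})_{i,j}|\geq\delta$.
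\end{itemize}

The uniform distribution satisfies (H1). For $\lambda\leq\frac12$, a perturbation $\one+\lambda V_n$ can be rewritten in the form \eqref{eq-Model}, with $2\lambda$ in place of $\lambda$ and another $K$. In (H2), the bound $\|\Rr_n\|\leq 1$ is a normalization. The last condition says that a coordinate subspace cannot stay close to coordinate subspaces for $m$ steps. It holds with $m=1$ if the entries of $\Rr_n$ of modulus at least $\delta$ include the diagonal and form a strongly connected graph. Hence very sparse matrices are allowed, such as a shifted discrete Laplacian on any connected graph. Some condition of this kind is needed, as $\Rr_n=\one$ shows. For a constant sequence $\Rr_n=\Rr$ with $\|\Rr\|\leq 1$, (H2) holds with $m=d^2$ and some $\delta>0$ whenever the matrices \eqref{eq-Model} act strongly irreducibly (see Section~\ref{sec-Coro}).

\vspace{.2cm}

Let $s_1(\Phi)\geq\dots\geq s_d(\Phi)$ denote the singular values of a matrix $\Phi$. If the sequence $(\Tt_n)$ is stationary and ergodic, the Lyapunov exponents are $\gamma_k=\lim_n\frac1n\log s_k(\Phi_n)$. The gap $\gamma_k-\gamma_{k+1}$ is the rate at which the dynamics on $k$-dimensional subspaces forgets its initial condition. If $\Rr_n=\Rr$ has eigenvalues of distinct moduli and $\lambda$ is small enough, the gaps are simply inherited from $\Rr$. For large $d$, however, most gaps of $\Rr$ are at most of order $d^{-1}$, and they may vanish. At fixed $\lambda$ the noise then dominates the local hyperbolicity. The question is whether the noise produces gaps of a reasonable size by itself. The main result says that it does. Let us set
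\begin{equation}
\label{eq-Rate}
\Lambda\;=\;\log\Big(\frac{2\,d\,m}{\lambda\,\delta}\Big)\;,
\qquad
\gamma_*\;=\;\frac{c\,\lambda^2}{d^{5}\,m^2\,\Lambda}\;.
\end{equation}

\begin{theo}
\label{theo-Main}
There is a constant $c>0$, depending only on $K$, such that the following holds under {\rm (H1)} and {\rm (H2)}. For all $k=1,\dots,d-1$ and $n\in\mathbb{N}$,
\begin{equation}
\label{eq-Main}
\PM\Big(\frac{s_k(\Phi_n)}{s_{k+1}(\Phi_n)}<e^{\gamma_* n}\Big)
\;\leq\;2\,e^{-\gamma_*^6\, n}\;.
\end{equation}
Hence $\liminf_n\frac1n\log\big(s_k(\Phi_n)/s_{k+1}(\Phi_n)\big)\geq\gamma_*$ almost surely. In particular, whenever the Lyapunov exponents exist,
$$
\gamma_k-\gamma_{k+1}\;\geq\;\gamma_*\;,\qquad k=1,\dots,d-1\;.
$$
\end{theo}

By conditioning, the theorem also covers random $\Rr_n$ that satisfy (H2) and are independent of the sequence $(V_n)$.

\vspace{.2cm}

A first consequence concerns the dynamics $F\mapsto\Tt_nF$ on the Grassmannian of $k$-dimensional subspaces of $\CM^d$. It is equipped with the metric $\textnormal{dist}(F,F')=(1-|\langle f,f'\rangle|^2)^{\frac12}$, where $f,f'\in\wedge^k\CM^d$ are unit vectors representing $F$ and $F'$.

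\begin{coro}
\label{coro-Mixing}
Under the hypotheses of Theorem~\ref{theo-Main}, all subspaces $F,F'$ of the same dimension $k\in\{1,\dots,d-1\}$ satisfy
$$
\PM\big(\textnormal{dist}(\Phi_nF,\Phi_nF')>e^{-\gamma_* n/2}\big)\;\leq\;4\,e^{-\gamma_*^6\,n}\;.
$$
If the $\Tt_n$ are identically distributed, there is a unique invariant (Furstenberg) measure $\mu_k$, and $|\EM\,h(\Phi_nF)-\int\textnormal{d}\mu_k\,h|\leq 5\,e^{-\gamma_*^6 n}$ for every $1$-Lipschitz function $h$ and every $F$.
\end{coro}

The second consequence concerns the \textit{random hopping model} on the strip $\ZM\times\{1,\dots,W\}$ with $W\geq2$. This is the self-adjoint operator
$$
(H\psi)(x)\;=\;\sum_{|y-x|=1}H_{x,y}\,\psi(y)\;,
\qquad
H_{x,y}\;=\;\overline{H_{y,x}}\;=\;e^{\lambda v_{x,y}+\imath\,\theta_{x,y}}\;.
$$
In the last formula the bonds $(x,y)$ are oriented in the positive coordinate directions. The $v_{x,y}$ are i.i.d. with a density as in (H1). The phases $\theta_{x,y}$ are i.i.d., independent of the $v_{x,y}$, and may vanish. Let $\gamma_1\geq\dots\geq\gamma_{2W}$ be the Lyapunov exponents of the transfer matrices of $H$ at energy $0$. Then $\gamma_W^{-1}$ is the localization length at the band center. Brouwer, Mudry, Simons and Altland \cite{BMSA} found, by a scaling theory for weak disorder, that it is finite for even $W$ and infinite for odd $W$.

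\begin{coro}
\label{coro-Hopping}
There is $c'>0$, depending only on $K$, such that for all $W\geq 2$ and $\lambda\in(0,1]$ every exponent has multiplicity exactly two, and distinct exponents differ by at least
$$
\Delta_W\;=\;\frac{c'\,\lambda^2}{W^{5}\,\log(2W/\lambda)}\;.
$$
For even $W$ one has $\gamma_W\geq\frac12\Delta_W$. For odd $W$ one has $\gamma_W=0$ and $\gamma_{W-1}\geq\Delta_W$.
\end{coro}

The form of the bound \eqref{eq-Rate} is essentially the right one, except for the powers of $d$ and $m$. If $\Rr_n=\Rr$ is unitary and the $v_{n,i}$ are i.i.d. and centered, then some gap is at most $2\lambda^2/(d-1)$ (see Section~\ref{sec-Coro}). Thus the factor $\lambda^2$ is optimal up to the logarithm, and a negative power of $d$ is unavoidable. The logarithmic dependence on $\delta$ is optimal as well. Indeed, for $d=2$, i.i.d. $v_{n,i}$ and $\Rr$ proportional to $\left(\begin{smallmatrix}1&\delta\\ \delta&1\end{smallmatrix}\right)$, the gap is of order $1/\log(1/\delta)$ as $\delta\to0$ \cite{GG,CGGH}.

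\vspace{.2cm}

Let us now discuss earlier work. Simplicity of the Lyapunov spectrum of i.i.d. products is the subject of the theorems of Guivarc'h and Raugi \cite{GR} and of Goldsheid and Margulis \cite{GM}, see also \cite{BL}. These give no estimate on the gaps. For isotropic ensembles the exponents can be computed \cite{New}, and for $\lambda\to0$ at fixed dimension there is a perturbation theory \cite{SB}. Dorsch and Schulz-Baldes \cite{DS} took up the regime in which $\lambda$ exceeds the local gaps of a large matrix $\Rr$. They bounded the Furstenberg measure on the sphere for Haar distributed noise. With transfer matrices in mind, they asked for a treatment of whole flags, of noise with few random entries, and of the time needed to reach equilibrium. De Moor, Dorsch and Schulz-Baldes \cite{DDS} then proved concentration bounds on Grassmannians, also for a model with only $d$ random entries. They need small $\lambda$, a macroscopic gap of $\Rr$, and subspaces of dimension at most of order $\lambda^{-1/5}$. Neither work bounds the gaps $\gamma_k-\gamma_{k+1}$.

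\vspace{.1cm}

Lower bounds on all gaps are known for noise which is absolutely continuous in all $d^2$ directions \cite{AFGQ}. Bednarski, DeWitt and Quas \cite{BDQ} obtained the sharp order $\lambda^2$ in that case, without tracking the dimension. The result closest to Theorem~\ref{theo-Main} is due to Drogin \cite{Dro}. He proved the sharp bound $c/W$ on all gaps for transfer matrices with full $W\times W$ GOE blocks, and a similar bound for Ginibre noise. Both \cite{BDQ} and \cite{Dro} use relative entropy on flag manifolds, in the spirit of \cite{Les}. This requires control of a density on the group, either for one step or for a product of several steps. With $d$ random entries per step, at least $d$ steps are needed before a density exists at all. For such noise and fixed $\lambda$, no polynomial bound on all gaps appears to be in the literature.

\vspace{.1cm}

The proof below uses neither a density on the group nor an invariant measure. It shares with \cite{Les,BDQ,Dro} the reduction to a two-dimensional quotient space. Its overall plan is to beat a boundary error by a term of order $\sqrt{N}$, as in the Imry-Ma argument \cite{AW} and in Schenker's work on band matrices \cite{Sch}. The new point is how this term is produced, namely by an exact identity for minors combined with an electrostatic inequality of Onsager's type \cite{Ons}.

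\vspace{.1cm}

The result has limitations. The power $d^5$ is presumably not optimal, and Bernoulli noise is not covered. Above all, the proof uses that the noise can shift $V_n$ by a multiple of the identity. The symplectic group contains no such dilations. Therefore the theorem does {\sl not} apply to the Anderson model on a strip, nor to the random hopping model away from the band center.

\section{Outline of the proof of Theorem~\ref{theo-Main}}
\label{sec-Outline}

From now on (H1) and (H2) are assumed and $k$ is fixed. The letter $C$ denotes constants depending only on $K$. Scalar products are linear in the second argument. For $a\leq b$ let $\Phi_{b,a}=\Tt_b\cdots\Tt_{a+1}$, and let $\Phi^{(j)}_{b,a}$ be its $j$th exterior power. Set
$$
\Gamma_j(a,b)\;=\;\log\|\Phi^{(j)}_{b,a}\|\;=\;\sum_{i=1}^j\log s_i(\Phi_{b,a})\;.
$$
The quantity to be bounded from below is
$$
\alpha(a,b)\;=\;\log\frac{s_k(\Phi_{b,a})}{s_{k+1}(\Phi_{b,a})}
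\;=\;2\,\Gamma_k(a,b)-\Gamma_{k-1}(a,b)-\Gamma_{k+1}(a,b)\;\geq\;0\;.
$$
Note that $\Lambda\geq\log 4$ and
\begin{equation}
\label{eq-Norms}
\|\Tt_n\|\;\leq\; e\;,\qquad\|\Tt_n^{-1}\|\;\leq\; e\,\delta^{-1}\;,
\qquad|\alpha(0,n+1)-\alpha(0,n)|\;\leq\;2\Lambda\;.
\end{equation}

The first ingredient is the only one which uses the irreducibility. It says that every minor of a long enough product is comparable to the largest one, up to a factor which is exponential in a power of $d$. Let $\ell=5dm$.

\begin{proposi}
\label{prop-Defect}
There is $C_0\geq1$, depending only on $K$, such that the following holds with $L_0=C_0\,d^2m$. Let $b-a\geq2\ell$ and $0\leq j\leq d$, and let $f,g\in\wedge^j\CM^d$ be non-zero and decomposable. Then
\begin{equation}
\label{eq-Defect}
Y\;=\;\Gamma_j(a,b)\,-\,\log\frac{|\langle g,\Phi^{(j)}_{b,a}f\rangle|}{\|f\|\,\|g\|}\;\geq\;0
\end{equation}
satisfies $\PM\big(Y>L_0(\Lambda+s)\big)\leq e^{-s}$ for all $s\geq0$.
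\end{proposi}

The same bound holds conditionally on $f$ and $g$ if the pair $(f,g)$ is random and independent of $V_{a+1},\dots,V_b$. Every such variable \eqref{eq-Defect} will be called a \textit{defect}. By a union bound, any defects $Y_1,\dots,Y_J$ satisfy
\begin{equation}
\label{eq-MaxDefect}
\EM\,\max_{i\leq J}Y_i\;\leq\;L_0\,(\Lambda+1+\log J)\;.
\end{equation}

\begin{lemma}
\label{lem-Additive}
Let $b-a\geq2\ell$. For every $j$ there is a defect $Y$ for the interval from $a$ to $b$, with $f$ and $g$ determined by $V_1,\dots,V_a$, such that
$$
0\;\leq\;\Gamma_j(0,a)+\Gamma_j(a,b)-\Gamma_j(0,b)\;\leq\;Y\;.
$$
In particular, $\alpha(0,b)\geq\alpha(0,a)+\alpha(a,b)-2Y$ with the defect $Y$ belonging to $j=k$.
\end{lemma}

Hence it is enough to find one length $N$, of polynomial size, at which $\EM\,\alpha$ exceeds a multiple of $L_0\Lambda$. Let $p\in\mathbb{N}$ and $N=2\ell(p+1)$. A \textit{site} is a pair $x=(t,i)$ of a time $t$ and an index $i\in\{1,\dots,d\}$. We use the following groups of sites:
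$$
X_0\;=\;\{(0,k+1),(N,k)\}\;,
\qquad
X_a\;=\;\{2\ell a\}\times\{1,\dots,d\}\;,\quad a=1,\dots,p\;.
$$
Their union is denoted by $X$. For a site $x=(t,i)$, let $r_x\in\CM^{k+1}$ consist of the first $k+1$ entries of the $i$th row of $\Phi_{t,0}$. The central object is the determinant
\begin{equation}
\label{eq-Bracket}
[x,y]\;=\;\det\big(r_x,\,r_y,\,r_{(N,1)},\dots,r_{(N,k-1)}\big)\;,\qquad x,y\in X\;.
\end{equation}
Its size is governed by $\alpha(0,N)$.

\begin{lemma}
\label{lem-Size}
There are bounded random variables $c_x$, and a random variable $Y_*\geq0$ with $\EM\,Y_*\leq CL_0(\Lambda+\log p)$, such that almost surely all $x\neq y$ in $X$ satisfy
$$
\big|\log|[x,y]|-c_x-c_y\big|\;\leq\;\alpha(0,N)+4\,Y_*\;.
$$
\end{lemma}

In particular, $\log|[x,y]|$ is integrable, and the last $k-1$ vectors in \eqref{eq-Bracket} are almost surely linearly independent. The quotient of $\CM^{k+1}$ by their span is two-dimensional. In a suitable basis of it, the classes $z_x\in\CM^2$ of the $r_x$ satisfy
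\begin{equation}
\label{eq-Points}
[x,y]\;=\;\det(z_x,z_y)\;.
\end{equation}
So the sites become points on the Riemann sphere, and $-\log|[x,y]|$ is their Coulomb interaction, up to terms depending on one point only. The next lemma is the key step. It places a neutral system of random charges on each time slice. Its mean potential is exactly constant in the past and exactly constant in the future, and the two constants differ by $\lambda$.

\begin{lemma}
\label{lem-Charges}
Let $1\leq a\leq p$ and $t=2\ell a$. There are real functions $q_x$ of $V_t$, for $x\in X_a$, with
$$
\sum_{x\in X_a}q_x\;=\;0\;,\qquad\sum_{x\in X_a}|q_x|\;\leq\;20\,K d\;,
$$
such that for every $y=(t',j)\in X\setminus X_a$
\begin{equation}
\label{eq-Step}
\EM\Big(\sum_{x\in X_a}q_x\log|[x,y]|\;\Big|\;(V_n)_{n\neq t}\Big)
\;=\;
\begin{cases}
\lambda\,(d-k)\;,& t'<t\;,\\
\lambda\,(d-k-1)\;,& t'>t\;.
\end{cases}
\end{equation}
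\end{lemma}

Thus two different slices do not interact on average, while each slice interacts with a dipole placed on $X_0$. The following deterministic inequality limits the total interaction.

\begin{lemma}
\label{lem-Coulomb}
Let a finite set $X$ be partitioned into groups $X_a$, and let $q_x\in\RM$ satisfy $\sum_{x\in X_a}q_x=0$ for every $a$. Suppose that $z_x\in\CM^2$, $c_x\in\RM$ and $U\geq 0$ satisfy $\big|\log|\det(z_x,z_y)|-c_x-c_y\big|\leq U$ for all $x\neq y$. Then
$$
\Ee\;=\;\sum_{a\neq a'}\;\sum_{x\in X_a}\sum_{y\in X_{a'}}q_x\,q_y\,\log|\det(z_x,z_y)|
\;\leq\;\big(2U+\log|X|+3\big)\sum_a\Big(\sum_{x\in X_a}|q_x|\Big)^2\;.
$$
\end{lemma}

These three lemmata force $\alpha$ to grow at least like a square root.

\begin{proposi}
\label{prop-Root}
For all $p\in\mathbb{N}$ and $n\geq 0$, and with $N=2\ell(p+1)$,
$$
\EM\,\alpha(n,n+N)\;\geq\;\frac{\lambda\sqrt{p}}{80\,Kd}\,-\,C\,L_0\,(\Lambda+\log p)\;.
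$$
\end{proposi}

\noindent {\bf Proof.} The hypotheses are invariant under time shifts, so let $n=0$. On $X_1,\dots,X_p$ use the charges of Lemma~\ref{lem-Charges}. On $X_0$ put $q_{(0,k+1)}=Q$ and $q_{(N,k)}=-Q$, where $Q=10Kd\sqrt{p}$. Let $\Ee$ be as in Lemma~\ref{lem-Coulomb}, for the vectors in \eqref{eq-Points}.

To compute the expectation of the term $(a,a')$ with $a\geq1$, multiply \eqref{eq-Step} by $q_y$ and sum over $y\in X_{a'}$. This is allowed because $q_y$ does not depend on $V_{2\ell a}$. For $a'\geq1$ the result is $0$, since $X_{a'}$ is neutral and lies at a single time. For $a'=0$ the result is $\lambda Q$. Each pair of groups occurs twice in $\Ee$, so that
$$
\EM\,\Ee\;=\;2\,p\,\lambda\, Q\;=\;20\,Kd\,\lambda\,p^{\frac32}\;.
$$
On the other hand, Lemmata~\ref{lem-Size} and \ref{lem-Coulomb} give
$$
\Ee\;\leq\;\big(2\,\alpha(0,N)+8\,Y_*+\log(pd+2)+3\big)\;800\,K^2d^2\,p\;.
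$$
Taking expectations proves the claim.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-Main}. Set $L=L_0\Lambda$ and $p=\lceil(A\,d\,L/\lambda)^2\rceil$ with $A\geq1$. Then $\log p\leq2\log A+C\Lambda$, and Proposition~\ref{prop-Root} gives
$$
\EM\,\alpha(n,n+N)\;\geq\;\frac{A\,L}{80K}-C\,L\,(1+\log A)\;\geq\;5L
$$
once $A$ is fixed large enough in terms of $K$. With this choice $N\leq C\,d^3mL^2\lambda^{-2}$, and hence $L/N\geq\lambda^2/(C\,d^5m^2\Lambda)$. If $c$ in \eqref{eq-Rate} is small enough, then
\begin{equation}
\label{eq-Constants}
8\,\gamma_*\leq\frac{L}{N}\;,\qquad L\leq\gamma_*^{-1}\;,\qquad4\Lambda\leq\gamma_*^{-1}\;,\qquad N\leq\gamma_*^{-2}\;.
\end{equation}

Let $Z_j=\alpha(0,jN)$. The conditional expectation of the defect in Lemma~\ref{lem-Additive} is at most $L_0(\Lambda+1)\leq2L$. Therefore
$$
\EM\big(Z_{j+1}-Z_j\,\big|\,V_1,\dots,V_{jN}\big)\;\geq\;5L-4L\;=\;L\;.
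$$
Moreover, $|Z_{j+1}-Z_j|\leq2\Lambda N$ by \eqref{eq-Norms}. Azuma's inequality yields
$$
\PM\Big(Z_j\leq\frac{jL}{2}\Big)\;\leq\;\exp\Big(-\frac{j\,L^2}{128\,\Lambda^2N^2}\Big)\;.
$$
Now let $n\geq\gamma_*^{-4}$ and $j=\lfloor n/N\rfloor\geq n/(2N)$. By \eqref{eq-Constants}, the last probability is at most $e^{-\gamma_*^6n}$. On the complementary event,
$$
\alpha(0,n)\;\geq\;Z_j-2\Lambda N\;\geq\;2\,\gamma_*n-\gamma_*^{-3}\;\geq\;\gamma_*n\;.
$$
For $n<\gamma_*^{-4}$ the r.h.s. of \eqref{eq-Main} exceeds $1$. This proves \eqref{eq-Main}. The almost sure statement follows from the Borel-Cantelli lemma.
\hfill $\Box$

\section{Details of the proofs of Lemmata~\ref{lem-Additive} to \ref{lem-Coulomb}}

For $I\subset\{1,\dots,d\}$ let $e_I$ be the wedge product of the standard basis vectors $e_i$ with $i\in I$, and let $e_{[j]}=e_1\wedge\dots\wedge e_j$. Recall that the norm of an exterior power of a matrix is attained at a decomposable unit vector.

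\vspace{.2cm}

\noindent {\bf Proof} of Lemma~\ref{lem-Additive}. The first inequality is the submultiplicativity of the norm. Let $f=\Phi^{(j)}_{a,0}h$, where $h$ is a measurably chosen decomposable unit vector at which $\|\Phi^{(j)}_{a,0}\|$ is attained. Let $Y$ be the defect of $f$ and $g=e_{[j]}$. Then
$$
\Gamma_j(0,b)\;\geq\;\log|\langle g,\Phi^{(j)}_{b,a}f\rangle|\;=\;\Gamma_j(0,a)+\Gamma_j(a,b)-Y\;.
$$
For the bound on $\alpha$, use this for $j=k$ and the first inequality for $j=k\pm1$.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Lemma~\ref{lem-Size}. Let $x=(t,i)$ and $y=(t',j)$ with $t\leq t'$. Let $\iota_i$ be the adjoint of $e_i\wedge\,\cdot\,$. Both maps have norm at most $1$ and preserve decomposability. Up to a sign, the determinant \eqref{eq-Bracket} arises by contracting $e_{[k+1]}$ successively with the corresponding rows of $\Phi_{t,0}$, $\Phi_{t',0}$ and $\Phi_{N,0}$. Therefore
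$$
[x,y]\;=\;\pm\,\langle g,\Phi^{(k)}_{t',t}\,f\rangle\;,
\qquad
f\;=\;\iota_i\,\Phi^{(k+1)}_{t,0}e_{[k+1]}\;,
\qquad
g\;=\;e_j\wedge\big(\Phi^{(k-1)}_{N,t'}\big)^*e_{[k-1]}\;.
$$
This shows that $\log|[x,y]|\leq G$, where
$$
G\;=\;\Gamma_{k+1}(0,t)+\Gamma_k(t,t')+\Gamma_{k-1}(t',N)\;.
$$
We claim that $G-\log|[x,y]|$ is bounded by a sum of at most three defects. Note that each of the three time intervals is either empty or of length at least $2\ell$.

Suppose first that $t<t'$. If $t=0$, then $i=k+1$ and $\|f\|=1$. Otherwise choose a set $I\ni i$ with $k+1$ elements. Then $\|f\|\geq|\langle e_I,\Phi^{(k+1)}_{t,0}e_{[k+1]}\rangle|$, so that $\log\|f\|$ is at least $\Gamma_{k+1}(0,t)$ minus a defect. Likewise, if $t'=N$, then $j=k$ and $\|g\|=1$. Otherwise choose a set $J\not\ni j$ with $k-1$ elements. Then $\|g\|\geq|\langle e_{[k-1]},\Phi^{(k-1)}_{N,t'}e_J\rangle|$, so that $\log\|g\|$ is at least $\Gamma_{k-1}(t',N)$ minus a defect. Finally, $(f,g)$ is independent of $V_{t+1},\dots,V_{t'}$, which provides the third defect.

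Suppose next that $t=t'$. Then $0<t<N$, $i\neq j$ and $[x,y]=\pm\langle e_i\wedge g,\Phi^{(k+1)}_{t,0}e_{[k+1]}\rangle$. As $k-1\leq d-2$, the set $J$ can be chosen to avoid both $i$ and $j$. The above lower bound on $\|g\|$ then also holds for $\|e_i\wedge g\|$. Since $e_i\wedge g$ is independent of $V_1,\dots,V_t$, two defects suffice. This proves the claim.

Let $Y_*$ be the maximum of all these defects and of the defects of Lemma~\ref{lem-Additive} in the degrees $k-1$ and $k$, for all pairs of times occurring in $X$. There are at most $5|X|^2$ of them, so \eqref{eq-MaxDefect} gives the bound on $\EM\,Y_*$. Set
$$
c_x\;=\;\log s_{k+1}(\Phi_{t,0})+\tfrac12\,\Gamma_{k-1}(0,N)\;.
$$
Apply Lemma~\ref{lem-Additive} to $\Gamma_k(t,t')$ and to $\Gamma_{k-1}(t',N)$, its statement being trivial for an empty interval. Up to an error in $[0,2Y_*]$, the quantity $G$ then equals
$$
\log s_{k+1}(\Phi_{t,0})+\log s_k(\Phi_{t',0})+\Gamma_{k-1}(0,N)\;=\;c_x+c_y+\alpha(0,t')\;.
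$$
Consequently,
$$
-3\,Y_*\;\leq\;\log|[x,y]|-c_x-c_y-\alpha(0,t')\;\leq\;2\,Y_*\;.
$$
Finally $0\leq\alpha(0,t')\leq\alpha(0,N)+2Y_*$, again by Lemma~\ref{lem-Additive}.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Lemma~\ref{lem-Charges}. Write $v=(v_1,\dots,v_d)$ for the diagonal of $V_t$ and $\rho$ for its joint density. It is supported by a product $I_1\times\dots\times I_d$ of intervals.

\vspace{.1cm}

\noindent {\bf Step 1.} \textit{There are real functions $\xi_1,\dots,\xi_d$ of $v$ with $\sum_i|\xi_i|\leq10Kd$ and the following property. If $u\in\RM^d\setminus\{0\}$, and $h$ is $\rho$-integrable with $h(v+su)=h(v)+\kappa s$ for all $s\in\RM$, then}
\begin{equation}
\label{eq-Score}
\EM\;h(v)\sum_{i=1}^du_i\,\xi_i\;=\;\kappa\;.
\end{equation}

\noindent Introduce the cut-off function
$$
\omega(v)\;=\;\min\big\{1\,,\,4Kd\,\min_i\textnormal{dist}(v_i,\RM\setminus I_i)\big\}\;.
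$$
By (H1) one has $\PM(\omega<1)\leq\frac12$, so that $\beta=\EM\,\omega\geq\frac12$. The function $\omega\rho$ is Lipschitz on $\RM^d$ and has compact support. Set
$$
\xi_i\;=\;-\,\frac{\partial_i(\omega\rho)}{\beta\,\rho}\;.
$$
As $\omega$ is $4Kd$-Lipschitz for the maximum norm, $\sum_i|\partial_i\omega|\leq4Kd$ almost everywhere. Also $\sum_i|\partial_i\log\rho|\leq Kd$ on the support of $\rho$. This gives the bound on $\sum_i|\xi_i|$. The l.h.s. of \eqref{eq-Score} equals $-\beta^{-1}\int\textnormal{d}v\;h\;u\cdot\nabla(\omega\rho)$. Integration by parts on each line parallel to $u$ turns this into $\kappa\,\beta^{-1}\int\textnormal{d}v\,\omega\rho=\kappa$.

\vspace{.1cm}

\noindent {\bf Step 2.} \textit{Fix all $V_n$ with $n\neq t$, and let $h_i(v)=\log|[(t,i),y]|$. Then}
\begin{equation}
\label{eq-Homogeneous}
h_i(v+s\,e_i)\;=\;h_i(v)+\lambda s\;,
\qquad
h_i\big(v+s\,(1,\dots,1)\big)\;=\;h_i(v)+\lambda\,k'\,s\;,
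\end{equation}
\textit{where $k'=k$ if $t'<t$, and $k'=k+1$ if $t'>t$.}

\vspace{.1cm}

\noindent The first shift multiplies $r_{(t,i)}$ by $e^{\lambda s}$. It does not change the other rows at time $t$, nor the rows at earlier times. Every row at a later time is a linear combination of the rows at time $t$, with coefficients that do not depend on $v$. Such a row therefore changes by a multiple of $r_{(t,i)}$. This has no effect on a determinant which contains $r_{(t,i)}$, and the first identity follows. The second shift multiplies all rows at times $\geq t$ by $e^{\lambda s}$ and leaves the earlier ones unchanged. The determinant contains exactly $k'$ rows at times $\geq t$. This proves the second identity.

\vspace{.1cm}

To conclude, set $q_{(t,i)}=\xi_i-\frac1d\sum_{j}\xi_j$. These charges sum to zero and satisfy the stated bound. By Lemma~\ref{lem-Size}, the $h_i$ are $\rho$-integrable for almost all $(V_n)_{n\neq t}$. Averaging over $v$ and using \eqref{eq-Score} and \eqref{eq-Homogeneous} gives
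$$
\sum_{i=1}^d\EM\,q_{(t,i)}\,h_i\;=\;\sum_{i=1}^d\Big(\lambda-\frac{\lambda\,k'}{d}\Big)\;=\;\lambda\,(d-k')\;,
$$
which is \eqref{eq-Step}.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Lemma~\ref{lem-Coulomb}. All groups are neutral. Hence $\Ee$ does not change if the $z_x$ are rescaled individually, or if one invertible matrix is applied to all of them. First replace $z_x$ by $e^{-c_x}z_x$. Then map a pair which maximizes $|\det(z_x,z_y)|$ to the standard basis. Now $e^{-2U}\leq|\det(z_x,z_y)|\leq1$ for $x\neq y$. In particular, all coordinates of all $z_x$ have modulus at most $1$. After normalizing the $z_x$ to unit vectors, one thus has
$$
1-B_{x,y}\;=\;|\det(z_x,z_y)|^2\;\geq\;\epsilon\;,\qquad x\neq y\;,
$$
where $B_{x,y}=|\langle z_x,z_y\rangle|^2$ and $\epsilon=\frac14e^{-4U}$. Let $n_0=\lceil|X|/\epsilon\rceil$ and define, also for $x=y$,
$$
E_{x,y}\;=\;\sum_{n=1}^{n_0}\frac{(B_{x,y})^n}{2n}\;.
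$$
The matrix $B$ is the entrywise product of a Gram matrix and its complex conjugate. By Schur's product theorem, $E$ is positive semi-definite. Its entries satisfy
$$
0\;\leq\;E_{x,y}\;\leq\;\tfrac12(1+\log n_0)\;\leq\;2U+\log|X|+2\;.
$$
For $x\neq y$, the power series of the logarithm gives
$$
\big|\log|\det(z_x,z_y)|+E_{x,y}\big|\;=\;\sum_{n>n_0}\frac{(B_{x,y})^n}{2n}\;\leq\;\frac{1}{2\,n_0\,\epsilon}\;\leq\;\frac{1}{2|X|}\;.
$$
Since $\sum_{x,y\in X}q_xq_yE_{x,y}\geq0$, it follows that
$$
\Ee\;\leq\;\sum_a\sum_{x,y\in X_a}q_x\,q_y\,E_{x,y}\;+\;\frac{1}{2|X|}\Big(\sum_{x\in X}|q_x|\Big)^2\;.
$$
In the first term use the bound on the entries of $E$. In the second use the Cauchy-Schwarz inequality, there being at most $|X|$ groups.
\hfill $\Box$

\section{Details of the proof of Proposition~\ref{prop-Defect}}

The main task is to bound the minors of a product of exactly $\ell$ factors from below. Let $\Omega=\{0,\dots,\ell\}\times\{1,\dots,d\}$, and let $\Omega'$ be the set of its sites with time $t\geq1$. For $x=(t,i)\in\Omega'$ set $w_x=e^{\lambda v_{t,i}}$ and $D_x=w_x\,\partial/\partial w_x$. A polynomial in the $w_x$ is called \textit{multi-affine} if it has degree at most one in each variable.

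\begin{lemma}
\label{lem-LogDerivative}
Let $h$ be a quotient of multi-affine polynomials. Then, for $x\in\Omega'$ and $M>0$,
$$
\PM\big(|D_xh|>M\,|h|\big)\;\leq\;\frac{60\,K}{\lambda\,M}\;.
$$
\end{lemma}

\noindent {\bf Proof.} Fix the other variables. One may assume that $h$ is not identically zero as a function of $w_x$. Then $|D_xh|/|h|\leq e\sum_\zeta|w_x-\zeta|^{-1}$, where $\zeta$ runs through the zeros of the numerator and the denominator. There are at most two of them. The event thus forces $|w_x-\zeta|<2e/M$ for one such $\zeta$. As the density of $w_x$ is bounded by $eK/\lambda$, the probability is at most $8e^2K/(\lambda M)$.
\hfill $\Box$

\vspace{.2cm}

Let us identify $\chi\in\CM^\Omega$ with a sequence $\chi(0),\dots,\chi(\ell)$ in $\CM^d$, and define $\Aa:\CM^\Omega\to\CM^{\Omega'}$ by
$$
(\Aa\chi)(t)\;=\;\chi(t)-\Tt_t\,\chi(t-1)\;.
$$
Then $\|\Aa\|\leq4$. Set $\tau_0=d^{-\frac12}(\delta/e)^\ell$. The next lemma is deterministic.

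\begin{lemma}
\label{lem-Spread}
Let $\Aa\psi=0$, $\|\psi(0)\|\geq1$ and $M\geq1$. Suppose that for each $x\in\Omega'$ there is $\chi^x\in\CM^\Omega$ with
$$
\Aa\chi^x\;=\;\psi_x\,e_x\;,\qquad|\chi^x_y|\;\leq\;M\,|\psi_y|\quad\textnormal{for all }y\in\Omega\;.
$$
Set $\eta=\delta/(100\,|\Omega|\,M)$. Then there is a time $t\geq1$ with $|\psi_{(t,i)}|\geq\tau_0\,\eta^{\ell+1}$ for all $i$.
\end{lemma}

\noindent {\bf Proof.} Consider the $\ell+1$ disjoint intervals $[\tau_0\eta^{n+1},\tau_0\eta^n)$ with $n=0,\dots,\ell$. One of them contains $|\psi_x|$ for at most $d$ sites $x$. Write it as $[\eta\tau,\tau)$ and set
$$
\Sigma\;=\;\{x\in\Omega:\,|\psi_x|\geq\eta\tau\}\;,
\qquad
\Sigma'\;=\;\{x\in\Omega':\,|\psi_x|\geq\tau\}\;,
\qquad
S_t\;=\;\{i:\,(t,i)\in\Sigma\}\;.
$$
Then $|\Sigma\setminus\Sigma'|\leq2d$. By \eqref{eq-Norms}, each $\psi(t)$ has a component of modulus at least $\tau_0$, so no $S_t$ is empty. It suffices to show that $S_t=\{1,\dots,d\}$ for some $t\geq1$.

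Let $\Xi:\CM^{\Sigma'}\to\CM^\Omega$ be the matrix with columns $\chi^x/\psi_x$. Then $\Aa\,\Xi\, u=u$ for all $u\in\CM^{\Sigma'}$. Split $\Xi=\Xi_1+\Xi_2$ into the rows in $\Sigma$ and those outside of $\Sigma$. The entries of $\Xi_2$ are bounded by $M\eta$, so that $\|\Xi_2\|\leq\delta/100$. Let $\Pi$ be the projection onto the coordinates in $\Omega'\setminus\Sigma$. As $\Pi u=0$, one finds
$$
\|\Xi_1u\|\;\geq\;\tfrac14\,\|u-\Aa\,\Xi_2u\|\;\geq\;\tfrac15\,\|u\|\;,
\qquad
\|\Pi\Aa\,\Xi_1u\|\;=\;\|\Pi\Aa\,\Xi_2u\|\;\leq\;\tfrac{\delta}{25}\,\|u\|\;.
$$
Thus the range of $\Xi_1$ has codimension at most $2d$ in $\CM^\Sigma$, and on this range $\Pi\Aa$ has norm at most $\delta/5$. Hence the restriction of $\Pi\Aa$ to $\CM^\Sigma$ has at most $2d$ singular values larger than $\delta/5$.

Up to a sign and to zero columns, this restriction is the direct sum over $t=1,\dots,\ell$ of the submatrices of $\Tt_t$ with columns in $S_{t-1}$ and rows outside of $S_t$. Let $\nu_t$ be the number of singular values of the $t$th submatrix which exceed $\delta/5$. Then
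$$
\sum_{t=1}^\ell\nu_t\;\leq\;2d\;,\qquad\qquad\nu_t\;\geq\;|S_{t-1}|-|S_t|\;.
$$
For the second inequality, consider the vectors supported by $S_{t-1}$ whose image under $\Tt_t$ vanishes on $S_t$. They form a space of dimension at least $|S_{t-1}|-|S_t|$. On this space the submatrix is bounded below by $\delta/e>\delta/5$.

Call a time $t$ bad if $\nu_t>0$ or $|S_t|>|S_{t-1}|$. There are at most $2d$ times of the first kind. The total decrease of $|S_t|$ is at most $2d$, so its total increase is at most $3d-1$. Hence fewer than $5d$ times are bad. As $\ell=5dm$, there are $m$ consecutive times $n+1,\dots,n+m$ which are not bad. The sets $S_n,\dots,S_{n+m}$ then have equal cardinality. Moreover, at each of these $m$ times one has $|(\Rr_t)_{i,j}|\leq e\delta/5<\delta$ for all $j\in S_{t-1}$ and $i\notin S_t$. By (H2), these sets cannot be proper.
\hfill $\Box$

\begin{lemma}
\label{lem-Block}
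For decomposable unit vectors $f,g\in\wedge^j\CM^d$, and for $n\geq0$ and $s\geq0$,
$$
\PM\Big(\log|\langle g,\Phi^{(j)}_{n+\ell,n}f\rangle|<-\,C\,d\,\ell\,(\Lambda+s)\Big)\;\leq\;\tfrac12\,e^{-s}\;.
$$
\end{lemma}

\noindent {\bf Proof.} One may take $n=0$ and $j\geq 1$. Write $f=f_1\wedge\dots\wedge f_j$ and $g=g_1\wedge\dots\wedge g_j$ with orthonormal families. Let $P_0=1$ and
$$
P_r\;=\;\det\big(\langle g_a,\Phi_{\ell,0}f_b\rangle\big)_{1\leq a,b\leq r}\;,\qquad r=1,\dots,j\;.
$$
The quantity to be estimated is $P_j$. Set $M=240\,Kd\,|\Omega|^2e^s/\lambda$.

Let $r<j$ and suppose that the polynomial $P_r$ is not identically zero. Then almost surely there is a unique $\psi$ with
$$
\Aa\psi=0\;,\qquad\psi(0)\in f_{r+1}+\textnormal{span}(f_1,\dots,f_r)\;,\qquad\psi(\ell)\perp g_1,\dots,g_r\;.
$$
There is also a unique sequence $\phi(t)=\Phi_{\ell,t}^*\,\phi(\ell)$ with
$$
\phi(\ell)\in g_{r+1}+\textnormal{span}(g_1,\dots,g_r)\;,\qquad\phi(0)\perp f_1,\dots,f_r\;.
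$$
Both $\psi(0)$ and $\phi(\ell)$ have norm at least $1$. The Schur complement formula gives
$$
h\;=\;P_{r+1}/P_r\;=\;\langle g_{r+1},\psi(\ell)\rangle\;.
$$
For $x\in\Omega'$, differentiating the equations for $\psi$ shows that $\chi^x=D_x\psi$ satisfies
$$
\Aa\chi^x=\psi_x\,e_x\;,\qquad\chi^x(0)\in\textnormal{span}(f_1,\dots,f_r)\;,\qquad\chi^x(\ell)\perp g_1,\dots,g_r\;.
$$
The pairing $\langle\phi(t),\chi^x(t)\rangle$ vanishes at $t=0$, and it changes only at the time of the site $x$. Therefore
\begin{equation}
\label{eq-Derivative}
D_xh\;=\;\langle\phi(\ell),\chi^x(\ell)\rangle\;=\;\overline{\phi_x}\;\psi_x\;.
\end{equation}

Let $F$ be the matrix with columns $f_1,\dots,f_{r+1}$. By Cramer's rule, $P_r\,\psi_{(t,i)}$ is the determinant of the matrix with rows $g_1^*\Phi_{\ell,0}F,\dots,g_r^*\Phi_{\ell,0}F$ and $e_i^*\Phi_{t,0}F$. As a function of any one variable $w_x$, this matrix is a constant plus $w_x$ times a matrix of rank at most one. The same holds for the matrices defining $P_r$ and $P_{r+1}$. Hence $h$ and all $\psi_y$ are quotients of multi-affine polynomials. By Lemma~\ref{lem-LogDerivative}, outside of an event of probability at most $2|\Omega|^2\cdot60K/(\lambda M)=e^{-s}/(2d)$, one has
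$$
|D_xh|\;\leq\;M|h|\;,\qquad|\chi^x_y|\;\leq\;M|\psi_y|\;,\qquad x\in\Omega'\;,\;\;y\in\Omega\;.
$$
When these bounds hold, take the time $t$ given by Lemma~\ref{lem-Spread}. By \eqref{eq-Norms} there is a site $x$ at this time with $|\phi_x|\geq\tau_0$. Now \eqref{eq-Derivative} implies
$$
|P_{r+1}/P_r|\;\geq\;M^{-1}\tau_0^2\,\eta^{\ell+1}\;\geq\;\exp\big(-C\,\ell\,(\Lambda+s)\big)\;.
$$
In particular $P_{r+1}$ is not identically zero. By induction, the argument thus applies to all $r=0,\dots,j-1$. Multiplying these at most $d$ inequalities proves the lemma.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Proposition~\ref{prop-Defect}. Let $f$ and $g$ be unit vectors. Factorize $\Phi^{(j)}_{b,a}=\Psi_3\Psi_2\Psi_1$, where $\Psi_1$ contains the first $\ell$ factors and $\Psi_3$ the last $\ell$ factors. The three matrices are independent, and $\|\Phi^{(j)}_{b,a}\|\leq e^{2d\ell}\|\Psi_2\|$. Let $u$ be a decomposable unit vector, determined by $\Psi_2$, at which $\|\Psi_2\|$ is attained. Then $f'=\Psi_2\Psi_1f$ is decomposable, and
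$$
\|f'\|\;\geq\;\|\Psi_2\|\;|\langle u,\Psi_1f\rangle|\;.
$$
Apply Lemma~\ref{lem-Block} to $\langle u,\Psi_1f\rangle$, conditionally on $\Psi_2$. Apply it also to $\langle g,\Psi_3f'\rangle/\|f'\|$, conditionally on $\Psi_1$ and $\Psi_2$. This shows $Y\leq2d\ell+2Cd\ell(\Lambda+s)$ with probability at least $1-e^{-s}$. Since $d\ell=5d^2m$, the proof is complete.
\hfill $\Box$

\section{Details of the proofs of Corollaries~\ref{coro-Mixing} and \ref{coro-Hopping}}
\label{sec-Coro}

\noindent {\bf Proof} of Corollary~\ref{coro-Mixing}. The first bound is trivial for $n\leq\gamma_*^{-6}$. So let $n>\gamma_*^{-6}$, which implies $n\geq2\ell$. The second largest singular value of $\Psi=\Phi^{(k)}_{n,0}$ is $e^{-\alpha(0,n)}\|\Psi\|$. Considering the area spanned by $\Psi f$ and $\Psi f'$ gives
$$
\textnormal{dist}(\Phi_nF,\Phi_nF')\;\leq\;\frac{e^{-\alpha(0,n)}\,\|\Psi\|^2}{\|\Psi f\|\,\|\Psi f'\|}\;\leq\;e^{-\alpha(0,n)+Y+Y'}\;,
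$$
where $Y$ and $Y'$ are the defects of $f$ and $f'$ with $g=e_{[k]}$. By \eqref{eq-Constants},
$$
L_0(\Lambda+\gamma_*^6n)\;\leq\;2L\,\gamma_*^6n\;\leq\;\tfrac14\,\gamma_*n\;.
$$
Thus each of the two defects exceeds $\frac14\gamma_*n$ with probability at most $e^{-\gamma_*^6n}$. Together with \eqref{eq-Main}, this proves the first claim.

In the identically distributed case an invariant measure $\mu_k$ exists by compactness. Draw $F'$ from it, independently of the $\Tt_n$. As $\textnormal{dist}\leq1$, the first claim gives $\EM\,\textnormal{dist}(\Phi_nF,\Phi_nF')\leq5\,e^{-\gamma_*^6n}$. This implies the second bound and hence the uniqueness of $\mu_k$.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Corollary~\ref{coro-Hopping}. Call a point $(n,j)$ of the strip even or odd according to the parity of $n+j$. The restrictions of a solution of $H\psi=0$ to the even and to the odd points are again solutions. The transfer matrices therefore split into two blocks of size $W$. The shift $n\mapsto n+1$ exchanges the two blocks and preserves the distribution of $H$. So both blocks have the same $W$ exponents.

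Let $\psi$ be a solution supported by the even points, and let $h_{n,j}=H_{(n,j),(n+1,j)}$. Define $u_n\in\CM^W$ by
$$
u_n(j)\;=\;\begin{cases}\overline{h_{n,j}}\;\psi(n,j)\;,&n+j\textnormal{ even}\;,\\ \psi(n+1,j)\;,&n+j\textnormal{ odd}\;.\end{cases}
$$
Up to factors with modulus in $[e^{-1},e]$, these are the values of $\psi$ at the even points of the columns $n$ and $n+1$. If $n+j$ is even, then $u_n(j)=\overline{h_{n,j}}\,u_{n-1}(j)$. If $n+j$ is odd, the equation $(H\psi)(n,j)=0$ reads
$$
u_n(j)\;=\;-\,h_{n,j}^{-1}\Big(u_{n-1}(j)+\sum_{|j'-j|=1}H_{(n,j),(n,j')}\,u_{n-1}(j')\Big)\;.
$$
Hence $u_n=e^{\lambda V_n}\,\Theta_n(\one+A_n)\,u_{n-1}$, with $v_{n,j}=(-1)^{n+j}\,v_{(n,j),(n+1,j)}$. Here $\Theta_n$ is a diagonal unitary determined by the phases. The matrix $A_n$ contains the vertical hoppings in the rows $j$ with $n+j$ odd, so that $A_n^2=0$ and $\|A_n\|\leq2e$. The $v_{n,j}$ satisfy (H1) and are independent of the matrices $\Rr_n=\frac17\Theta_n(\one+A_n)$.

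These matrices satisfy (H2) with $m=2$ and $\delta=\frac1{49}$. The norm bounds follow from $(\one+A_n)^{-1}=\one-A_n$, and all non-zero entries of $\Rr_n$ have modulus at least $\delta$. Suppose that $S_0,S_1,S_2$ violate the last condition in (H2). The diagonal entries force $S_0=S_1=S_2$. The entries $(j\pm1,j)$ are non-zero at one of any two consecutive times. So this set contains the neighbors of each of its elements, which is impossible for a non-empty proper subset.

By Theorem~\ref{theo-Main}, the $W$ exponents of one block are separated by at least $\Delta_W$. This proves the first claim. The others follow from the symmetry $\gamma_{2W+1-k}=-\gamma_k$, which holds because the transfer matrices of a self-adjoint operator preserve the Wronskian.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Remark} Let us finally verify two comments made in Section~1, both for $\Rr_n=\Rr$ with $\|\Rr\|\leq 1$.

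Suppose that (H2) fails with $m=d^2$ for every $\delta>0$. Then there is a non-trivial coordinate subspace $F$ such that $\Rr^tF$ is a coordinate subspace for all $t\leq d^2$. Equivalently, $F$ is invariant under $\Rr^{-t}D\,\Rr^t$ for all diagonal $D$ and all $t\leq d^2$. The Cayley-Hamilton theorem, applied to conjugation by $\Rr$, extends this to all $t\geq0$. Thus the $\Rr^tF$ form a finite family of proper subspaces whose union is invariant under every $\Tt_n$. So strong irreducibility fails.

Now let $\Rr$ be unitary and let the $v_{n,i}$ be i.i.d. and centered. For every vector $u$, Hoeffding's lemma gives $\EM\,\|\Tt_nu\|^2=\|u\|^2\,\EM\,e^{2\lambda v_{n,1}}\leq e^{2\lambda^2}\|u\|^2$. Hence $\gamma_1\leq\lambda^2$. The same argument for $(\Tt_n^*)^{-1}=e^{-\lambda V_n}\Rr$ shows $\gamma_d\geq-\lambda^2$. So some gap is at most $2\lambda^2/(d-1)$. An example is the discrete Fourier transform, which satisfies (H2) with $m=1$ and $\delta=d^{-\frac12}$.
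\hfill $\diamond$

\end{document}
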